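# Stiffness without moments: true on tori, false on G/Λ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let μ be any probability measure on GL_d(ℤ) whose support generates a completely reducible group. We prove that every μ-stationary probability measure on 𝕋^d is invariant. This settles Furstenberg's stiffness conjecture for SL_d(ℤ) with no moment assumption. On finite-volume quotients of simple Lie groups the opposite happens: every countable Zariski dense subgroup carries a symmetric, finite-entropy random walk with a non-invariant stationary measure. So the moment assumption in the Benoist–Quint theorem cannot be removed there.

## 1. Introduction

Let a countable group Γ act on a space X, and let μ be a probability measure whose support generates Γ as a group. A probability measure ν on X is *stationary* if ν = Σ μ(g) gν. The action is *μ-stiff* if every stationary measure is Γ-invariant.

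### Previous results

Furstenberg [F] proved that the action of SL_d(ℤ) on 𝕋^d is stiff for certain special μ. He conjectured that it is stiff for every μ whose support generates SL_d(ℤ). The subsequent general results all restrict the tails of μ.

- Bourgain, Furman, Lindenstrauss and Mozes [BFLM] proved stiffness on 𝕋^d for strongly irreducible proximal groups, assuming ∫‖g‖^ε dμ < ∞. He and de Saxcé [HS] extended their equidistribution theorem to all semisimple Zariski closures, under the same moment condition.
- Benoist and Quint [BQ1, BQ2] proved stiffness on tori and on finite-volume spaces G/Λ. They assume that μ is compactly supported and that the Zariski closure is semisimple without compact factors.
- Eskin and Lindenstrauss [EL] weakened compact support to ∫ log‖g‖ dμ < ∞. Bénard and de Saxcé [BdS] then proved equidistribution under this condition, answering a question of Benoist and Quint. Some non-semisimple groups are covered under expansion hypotheses [EL, PSS].

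To my knowledge, a finite first moment is the weakest general hypothesis known in either setting, and it was unknown whether any moment is needed.

### New results

**Theorem A.** *Let μ be any probability measure on GL_d(ℤ). Suppose that the group Γ generated by its support acts completely reducibly on ℚ^d. Then every μ-stationary probability measure on 𝕋^d is Γ-invariant.*

*If d ≥ 2 and Γ acts strongly irreducibly on ℝ^d, as SL_d(ℤ) does, then every such measure is a convex combination of Haar measure and uniform measures on finite orbits.*

No moment, symmetry, proximality or expansion is assumed. The Zariski closure may have compact factors and a central torus. In this generality the theorem appears to be new even for finitely supported μ. Complete reducibility cannot be dropped (Example 4.5).

**Theorem B.** *Let G be a connected non-compact simple Lie group with finite centre, Λ a lattice containing the centre, and Γ < G a countable Zariski dense subgroup. There is a symmetric probability measure μ with support Γ and finite Shannon entropy that has a non-atomic stationary probability measure on G/Λ singular to every Γ-invariant probability measure.*

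For example, SL_2(ℤ) is stiff on 𝕋² for every μ, but not on SL_2(ℝ)/SL_2(ℤ).

In [BFLM], stiffness is deduced from equidistribution of the walk. That route cannot give Theorem A:

**Theorem C.** *There is a symmetric, fully supported, finite-entropy probability measure μ on SL_2(ℤ) such that μ^{∗n} ∗ δ_x → δ_0 for the irrational point x = (√2, 0) ∈ 𝕋².*

### The method

The starting point is the work of Cascioli, Gilabert Vio and Silva [CGS] on the space of subgroups. They consider points p for which every finite piece Zp of the orbit can be moved close to p by a single group element. Using the record times of [FHTV, EK], they show that such collapsing produces a boundary for some μ. In the other direction, they use the fact that boundary convergence moves finitely many translates together to extract an algebraic constraint: the subgroups must be normalish.

We use both directions of this idea. On the torus, stationarity collapses the orbit of the *measure* ν. The linear relations among matrices then give an algebraic constraint. This constraint no longer involves μ, so we can analyse it with an auxiliary averaging scheme of our own choice. On G/Λ, multiple mixing shows that collapsing is typical, and record times give Theorem B.

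**Notation.** The walk is w_n = g_1⋯g_n, with g_i independent of law μ. The semigroup generated by supp μ is S. We write e(t) = exp(2πit). Characters of 𝕋^d are row vectors a ∈ ℤ^d, and ν̂(a) = ∫ e(ax) dν(x).

## 2. Standard lemmas

A function f on Γ is *harmonic* if f(g) = Σ_h μ(h) f(gh). The first lemma goes back to Furstenberg and to Guivarc'h–Raugi.

**Lemma 2.1.** *If f is bounded and harmonic, then f(w_n) converges almost surely to a limit with mean f(1). For each s ∈ S, the sequence f(w_n s) almost surely has the same limit.*

*Proof.* The sequence f(w_n) is a bounded martingale. Choose k with μ^{∗k}(s) > 0. By orthogonality of martingale increments,

$$\mu^{*k}(s)\sum_n \mathbb E|f(w_ns)-f(w_n)|^2\le \sum_n\big(\mathbb E|f(w_{n+k})|^2-\mathbb E|f(w_n)|^2\big)\le k\|f\|_\infty^2 .$$

Hence f(w_n s) − f(w_n) → 0 almost surely. ∎

Let ν be a probability measure on 𝕋^d. Call ρ an **S-limit** of ν if there is a single sequence γ_m ∈ Γ such that

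$$\gamma_m s\nu\to\rho\qquad\text{for every } s\in S .$$

This is the analogue for measures of the collapsing condition in [CGS].

If ν is stationary, apply Lemma 2.1 to g ↦ ∫ φ d(gν), for φ in a countable dense subset of C(𝕋^d). We obtain:

$$\nu_\omega=\lim w_n\nu \text{ exists and is an } S\text{-limit of }\nu\text{ almost surely, and } \mathbb E\,\nu_\omega=\nu. \tag{1}$$

**Lemma 2.2.**

(a) *A finite stationary measure on a countable Γ-set is invariant and is carried by finite orbits.*

(b) *Let Γ′ < Γ have finite index, and let μ′ be the law of the first return of w_n to Γ′. Then supp μ′ generates Γ′, and every μ-stationary measure ν is μ′-stationary. If such a ν is Γ′-invariant, it is Γ-invariant.*

*Proof.* (a) In an orbit of positive mass, the points of maximal mass form a finite set. By stationarity this set is stable under s^{-1} for each s ∈ supp μ, so it is the whole orbit.

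(b) The walk on the finite set Γ′\Γ is irreducible, so the return time is finite. Optional stopping shows that ν is μ′-stationary.

Every element of S ∩ Γ′ is a product of elements of supp μ′. For each coset c choose u_c, u′_c ∈ S ∪ {1} with Γ′u_c = c and u_c u′_c ∈ Γ′, taking u_{Γ′} = 1. The Schreier generators of Γ′ are

$$u_c s u_{cs}^{-1}=(u_c s u'_{cs})(u_{cs}u'_{cs})^{-1},\qquad s\in\operatorname{supp}\mu .$$

They therefore lie in the group generated by supp μ′.

If ν is Γ′-invariant, each harmonic function g ↦ gν(A) factors through a finite quotient of Γ. It is constant by the maximum principle. ∎

## 3. The model case S = SL_d(ℤ)

This case includes every symmetric generating measure on SL_d(ℤ), d ≥ 2. It needs only Weyl's equidistribution theorem.

**Lemma 3.1.** *There is a polynomial map P: ℤ^k → SL_d(ℤ) such that, for every non-torsion y ∈ Hom(M_d(ℤ), 𝕋),*

$$N^{-k}\sum_{n\in\{1,\dots,N\}^k}e\big(y(P(n))\big)\to0 .$$

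*Proof.* Let P be a product of elementary matrices in independent variables, long enough that P(ℚ^k) = SL_d(ℚ). Write y(A) = tr(θA) mod 1, where θ is a real matrix not in M_d(ℚ).

The matrices g − 1, for g ∈ SL_d(ℚ), span M_d(ℚ). Hence the polynomial tr(θP) has an irrational non-constant coefficient, and Weyl's theorem applies. ∎

Let ρ be an S-limit of ν along (γ_m), and let a ≠ 0. For x ∈ 𝕋^d, define a character of M_d(ℤ) by y_{m,x}(A) = aγ_m A x. Take x with law ν, and let σ be a limit point of the laws of y_{m,x}.

For every s ∈ SL_d(ℤ), the law of y(s) under σ equals the law of ax under ρ. In particular ρ̂(a) = ∫ e(y(s)) dσ(y). Average over s = P(n), and then use s = 1:

$$|\hat\rho(a)|\le\sigma\{y\text{ is torsion}\}\le\rho\{x: ax\in\mathbb Q/\mathbb Z\}.$$

By (1), every stationary ν satisfies

$$|\hat\nu(a)|\le\nu\{x:ax\in\mathbb Q/\mathbb Z\}. \tag{2}$$

The map x ↦ {a ∈ ℤ^d : ax ∈ ℚ/ℤ} is equivariant and takes values in the countable set of primitive sublattices. Only 0 and ℤ^d have finite orbits. By Lemma 2.2(a), the restriction of ν to the irrational points gives no mass to the sets in (2). This restriction is stationary, so by (2) it is a multiple of Haar measure. The restriction to the rational points is invariant by Lemma 2.2(a). This proves Theorem A in the model case.

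## 4. Proof of Theorem A

We first prove a general form of (2), and then deduce invariance.

### 4.1. Two cited theorems

Both concern a finitely supported measure μ_1. Suppose that its support F generates a Zariski dense subgroup of a connected semisimple algebraic group H, and that F lies in the identity component H⁺ of H(ℝ).

A real H-module decomposes as U = U_0 ⊕ ⋯ ⊕ U_r. Here U_i is the sum of the simple submodules with top Lyapunov exponent λ_i, where λ_0 = 0 and λ_i > 0 for i ≥ 1. By a theorem of Furstenberg, U_0 is the sum of the simple submodules on which H(ℝ) is bounded.

The first result is the case W_0 = 0 of [HS, Theorem 1.1].

**Theorem HS (He–de Saxcé).** *Suppose that F preserves a lattice M ⊂ U, and that the orbit of ξ ∈ M^∗ spans U^∗. Fix t ∈ (0, 1/2) and θ ∈ (0, 1). There are q ∈ ℕ and B > 0 such that the following holds for all large n. Every y ∈ U/M with*

$$\Big|\int e(\xi(hy))\,d\mu_1^{*n}(h)\Big|\ge t$$

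*has a lift u + v_0 + ⋯ + v_r, where u ∈ q^{-1}M, v_i ∈ U_i, ‖v_0‖ ≤ B, and ‖v_i‖ ≤ exp(−θλ_i n) for i ≥ 1.*

The second result combines [BS, Theorems 1.3, 1.4 and 1.9]. Here κ is the Cartan projection.

**Theorem BS (Breuillard–Sert).** *The sets κ(F^n)/n converge in the Hausdorff metric to a convex body whose interior contains the Lyapunov vector of μ_1.*

So there are θ_0 ∈ (0, 1) and h_n ∈ F^n such that κ(h_n)/n tends to θ_0 times the Lyapunov vector. Applying highest weights gives

$$\|h_n|_{U_i}\|\le \exp(\theta_0\lambda_i n+o(n))\qquad(i\ge1). \tag{3}$$

### 4.2. Algebraic preparation

By Lemma 2.2(b), we may pass to finite-index subgroups of Γ. So assume that its Zariski closure G is connected. It is reductive by complete reducibility.

Let H = [G, G], and let Z be the connected centre of G. The product map Z × H → G is a ℚ-isogeny, and isogenies preserve arithmeticity [PR, Theorem 4.1]. We may therefore also assume that

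$$\Gamma\subset Z(\mathbb Z)\cdot\big(H(\mathbb Z)\cap H^+\big). \tag{4}$$

**Lemma 4.1.** *If H ≠ 1, there are z ∈ Z(ℤ) and a finite set F ⊂ H(ℤ) ∩ H⁺ such that zF ⊂ S and F generates a Zariski dense subgroup of H.*

*Proof.* The Zariski closure of the semigroup S is a group, so it is G. Hence the commutators st(ts)^{-1}, for s, t ∈ S, generate a Zariski dense subgroup of H. In characteristic zero, a Zariski dense subgroup of a connected semisimple group contains a finitely generated Zariski dense subgroup [T, Theorem 3]. So finitely many pairs (s_i, t_i) suffice.

Put u_i = ∏_{j≠i} s_j t_j, and let T consist of the elements s_i t_i u_i and t_i s_i u_i. These are products of the same letters in different orders. By (4), T = zF for a single z ∈ Z(ℤ) and some F ⊂ H(ℤ) ∩ H⁺. The set FF^{-1} contains the chosen commutators. ∎

Let E ⊂ M_d(ℚ) be the ℚ-span of H(ℚ). It is a semisimple algebra; let C be its centre. Since G = ZH, **C commutes with G**.

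Write E_ℝ = E ⊗ ℝ and C_ℝ = C ⊗ ℝ. Let p ∈ C_ℝ be the sum of the units of those simple factors of E_ℝ in which H(ℝ) has bounded image. For every E_ℝ-module U, the submodule U_0 above equals pU. Put V_0 = pℝ^d. This subspace is Γ-invariant.

Call a subspace W ⊂ ℝ^d *admissible* if it is rational and C-invariant. For such W, define the Borel set

$$X_W=(\mathbb Q^d+V_0+W)/\mathbb Z^d\subset\mathbb T^d .$$

**Lemma 4.2.** *If W and W′ are admissible, then X_W ∩ X_{W′} = X_{W∩W′}.*

*Proof.* Since C is semisimple, ℝ^d is a direct sum A_0 ⊕ A_1 ⊕ A_2 ⊕ A_3 of admissible subspaces with W = A_0 ⊕ A_1 and W′ = A_0 ⊕ A_2. The four projections are rational and commute with p. So they preserve D = ℚ^d + V_0.

If x lies in both D + W and D + W′, its components in A_1, A_2 and A_3 lie in D. Thus x ∈ D + A_0. The other inclusion is clear. ∎

### 4.3. The key inequality

For a ∈ ℤ^d, let W_a = {v ∈ ℝ^d : acv = 0 for all c ∈ C}. This is an admissible subspace of ker a.

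**Proposition 4.3.** *If ρ is an S-limit of a probability measure ν, then |ρ̂(a)| ≤ ρ(X_{W_a}).*

*Proof.* If H = 1, then V_0 = ℝ^d and there is nothing to prove. Otherwise take z and F from Lemma 4.1, and let μ_1 be uniform on F. Since z is central, z^n F^n ⊂ S. Let (γ_m) be a sequence defining ρ.

*Step 1: an auxiliary torus.* Let R be the ring E ∩ M_d(ℤ), and put

$$Y=\operatorname{Hom}(R,\mathbb T)=E_{\mathbb R}^*/R^*,\qquad Y_C=\operatorname{Hom}(R\cap C,\mathbb T).$$

The group H(ℤ) acts on Y by (hy)(A) = y(Ah). Let res: Y → Y_C be restriction, and define π: 𝕋^d → Y_C by π(x)(c) = acx.

For fixed n, define y_{m,n,x} ∈ Y by

$$y_{m,n,x}(A)=a\gamma_m z^nAx .$$

Take x with law ν, and let σ_n be a limit point, as m → ∞, of the laws of y_{m,n,x}.

Because C commutes with G, we have res(h y_{m,n,x}) = π(γ_m z^n h x). For h ∈ F^n we have z^n h ∈ S, so γ_m z^n hν → ρ. Therefore

$$\operatorname{res}_*(h\sigma_n)=\pi_*\rho\qquad\text{for every }h\in F^n. \tag{5}$$

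*Step 2: average (5) over h.* Fix t ∈ (0, 1/2), and set

$$B_n=\Big\{y\in Y:\Big|\int e(y(h))\,d\mu_1^{*n}(h)\Big|\ge t\Big\}.$$

Evaluating (5) at the character 1 ∈ R ∩ C gives ρ̂(a) = ∫ e(y(h)) dσ_n(y) for each h ∈ F^n. Averaging gives

$$|\hat\rho(a)|\le t+\sigma_n(B_n). \tag{6}$$

*Step 3: apply (5) to a slowly growing word.* Take θ_0 and h_n as in (3), and fix θ ∈ (θ_0, 1). Apply Theorem HS with U = E_ℝ^∗, M = R^∗ and ξ = 1 ∈ R. The orbit of ξ spans E_ℝ by Zariski density.

For large n, each y ∈ B_n has a lift u + v_0 + ⋯ + v_r as in that theorem. Apply h_n to this lift.

- The vector h_n u stays in q^{-1}R^∗.
- The vector h_n v_0 stays in a fixed closed ball B′ of pE_ℝ^∗.
- For i ≥ 1, we have ‖h_n v_i‖ ≤ exp(−(θ − θ_0)λ_i n + o(n)), which tends to 0.

Let K ⊂ Y be the image of q^{-1}R^∗ + B′. It is compact and independent of n. For every δ > 0, the set h_n B_n eventually lies in the closed δ-neighbourhood K_δ of K. By (5) with h = h_n, we get σ_n(B_n) ≤ π_∗ρ(res K_δ) for large n. Letting δ → 0 gives

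$$\limsup_n\sigma_n(B_n)\le\rho\big(\pi^{-1}(\operatorname{res}K)\big). \tag{7}$$

*Step 4: π^{-1}(res K) ⊂ X_{W_a}.* The map π lifts to ℓ: ℝ^d → C_ℝ^∗, given by ℓ(x)(c) = acx. This map is rational and C-linear, with kernel W_a. By semisimplicity there is a rational C-linear map τ: C_ℝ^∗ → ℝ^d with ℓτℓ = ℓ.

Suppose that x mod ℤ^d lies in π^{-1}(res K). Then ℓ(x) is a rational vector plus an element of pC_ℝ^∗. Hence τℓ(x) ∈ ℚ^d + V_0. Also x − τℓ(x) ∈ W_a. This proves the inclusion.

Now (6) and (7) give |ρ̂(a)| ≤ t + ρ(X_{W_a}). Let t → 0. ∎

By (1), every stationary probability measure ν satisfies

$$|\hat\nu(a)|\le\nu(X_{W_a}). \tag{8}$$

### 4.4. Invariance

The next lemma handles the directions in V_0.

**Lemma 4.4.** *Let L be the closure of the image of Γ in GL(V_0). Let f be a bounded continuous function on L with f(u) = Σ μ(g) f(ug). Then f(s) = f(1) for all s ∈ S.*

*Proof.* For ψ ∈ C_c(L), put f_ψ(g) = ∫ ψ(u) f(ug) du, using right Haar measure. These functions are bounded and harmonic. They converge pointwise to f along an approximate identity. Moreover, sup_g |f_ψ(u′g) − f_ψ(ug)| → 0 as u′ → u. So we may assume that f has this uniform continuity property.

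Use (4) to fix a decomposition g = z_g h_g for each g ∈ Γ. Then k_n = (h_{g_1}⋯h_{g_n})|_{V_0} is a random walk on a compact group. By Poincaré recurrence, almost surely k_n → 1 along a subsequence.

On V_0 we have w_n s = (k_n s k_n^{-1}) w_n. Hence f(w_n s) − f(s w_n) → 0 along that subsequence.

Apply Lemma 2.1 to f and to the harmonic function g ↦ f(sg). The sequences f(w_n s) and f(s w_n) converge almost surely, to limits with means f(1) and f(s) respectively. The two limits agree, so f(s) = f(1). ∎

*Proof of Theorem A.* By Lemma 4.2, each x ∈ 𝕋^d has a smallest admissible subspace W(x) with x ∈ X_{W(x)}. For W admissible and r ∈ ℚ^d/ℤ^d, define the cell

$$P(W,r)=\{x: W(x)=W,\ \ x\in r+V_0+W \bmod \mathbb Z^d\}.$$

The distinct nonempty cells form a countable Borel partition, which Γ permutes.

Let ν be stationary. By Lemma 2.2(a), only cells with finite orbit have positive mass. The restriction of ν to the union of the cells in one orbit is stationary. So by Lemma 2.2(b), it suffices to show that ν|_P is invariant under a finite-index subgroup, for each cell P = P(W, r) of positive mass.

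Pass to the finite-index subgroup that preserves P and fixes r, with its first-return measure. This changes none of G, C and V_0, and ν|_P is stationary for the new measure. We may thus assume that ν(P) = 1 and that Γ preserves W and fixes r.

We show that ν̂(as) = ν̂(a) for all a ∈ ℤ^d and s ∈ supp μ.

*Case 1: a does not vanish on W.* Then W ⊄ W_a, so P ∩ X_{W_a} = ∅ by minimality of W(x). By (8), ν̂(a) = 0. The character as does not vanish on W either, so ν̂(as) = 0.

*Case 2: a vanishes on W.* Choose a Borel map v: P → V_0 with x ∈ r + v(x) + W mod ℤ^d. For u ∈ L, put

$$f(u)=e(ar)\int e\big(a\,u\,v(x)\big)\,d\nu(x).$$

This function is bounded and continuous, and f(g) = ν̂(ag) for g ∈ Γ. It is harmonic on the image of Γ by stationarity, and hence on L by continuity. Lemma 4.4 gives ν̂(as) = ν̂(a).

Thus ν is invariant.

Finally, suppose that Γ is strongly irreducible on ℝ^d and d ≥ 2. Then V_0 is 0 or ℝ^d. If V_0 = ℝ^d, then H(ℤ) is finite, and Γ is virtually abelian by (4). An irreducible abelian subgroup of GL_d(ℤ) with d ≥ 2 must have d = 2 and act by complex scalars of modulus one. It is then finite, contradicting strong irreducibility.

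So V_0 = 0. A cell with finite orbit has W = 0 or W = ℝ^d. If W = 0, the cell is a rational point. If W = ℝ^d, Case 1 shows that ν|_P is a multiple of Haar measure. ∎

**Example 4.5.** Let α = −(1+√5)/2 and β = (3−√5)/2. Let μ be uniform on the two matrices

$$A_j=\begin{pmatrix}2&1&0\\1&1&j\\0&0&1\end{pmatrix},\qquad j=0,1 .$$

They preserve the injectively immersed line t ↦ (t, αt, α) in 𝕋³, and act on it by t ↦ βt + j. The associated self-similar Cantor measure is stationary but not A_0-invariant. So Theorem A fails without complete reducibility.

## 5. Proofs of Theorems B and C

### 5.1. The record construction

The next proposition adapts [CGS, Theorem A], whose proof builds on [FHTV, EK].

**Proposition 5.1.** *Let a countable group Γ act by homeomorphisms on a complete separable metric space X, and let x, y ∈ X. Suppose that for every finite D ⊂ Γ and every neighbourhood U of y, there is b ∈ Γ with*

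$$bDx\cup b^{-1}Dx\subset U. \tag{9}$$

*In each case below, the conclusion holds for some symmetric, fully supported μ of finite entropy.*

(i) *If y is fixed by Γ, then w_n x → y almost surely.*

(ii) *If y = x is not fixed by Γ, then w_n x converges almost surely. The law of the limit is stationary, non-atomic, and singular to every invariant probability measure.*

*Proof.* *Construction.* Enumerate Γ as γ_1, γ_2, …, and put ε_0 = 1. We choose ε_j and b_j inductively.

Let Δ_j be the finite set of products of at most j² elements of {γ_i^{±1}, b_i^{±1} : i < j}, including the empty product. Choose 0 < ε_j ≤ ε_{j−1}/2. In case (ii), also require that Δ_j x be at distance more than 2ε_j from the closed set of Γ-fixed points. By (9), we can choose b_j with

$$d(u\,b_j^{\pm1}v\,x,\ u\,y)\le\varepsilon_j\qquad\text{for all }u,v\in\Delta_j. \tag{10}$$

To sample from μ, first choose a label J ≥ 1 with ℙ(J = j) = 1/(j(j+1)). Given J = j, take γ_j with probability 2^{−j}, and b_j otherwise. Then invert the result with probability 1/2. This measure is symmetric and fully supported. Its entropy is at most H(J) + log 4 < ∞.

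*Records.* Let M_n be the largest of the first n labels. Since ℙ(J ≥ j) = 1/j, we have three summable estimates.

- The probability that M_n < √n is (1 − 1/⌈√n⌉)^n.
- The first two labels that are at least j both equal j with probability (j+1)^{−2}.
- The first step with label j takes the γ_j option with probability 2^{−j}.

By Borel–Cantelli, almost surely the following holds for all large n. We have n ≤ M_n². The label j = M_n occurs at exactly one time T ≤ n, and g_T = b_j^{±1}. Thus w_n = w_{T−1} b_j^{±1} v with w_{T−1}, v ∈ Δ_j. By (10),

$$d(w_nx,\ w_{T-1}y)\le\varepsilon_{M_n}. \tag{11}$$

This proves (i).

*Convergence in case (ii).* Let T_1 < T_2 < ⋯ be the times at which M_n increases, and let R_k be the label at time T_k. Put x_k = w_{T_k−1}x. For large k, (11) gives d(w_n x, x_k) ≤ ε_{R_k} whenever T_k ≤ n < T_{k+1}. In particular, d(x_{k+1}, x_k) ≤ ε_{R_k}.

Hence w_n x converges to a point ζ with d(ζ, x_k) ≤ 2ε_{R_k} for large k. Since x_k ∈ Δ_{R_k}x, the point ζ is not Γ-fixed.

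*The limit law.* Let ν be the law of ζ. We have ζ = w_n ζ_n, where ζ_n has law ν and is independent of g_1, …, g_n. So ν is stationary, and w_n ν is the conditional law of ζ given g_1, …, g_n. By martingale convergence, w_n ν → δ_ζ almost surely.

Suppose that m is an invariant probability measure and that ν ∧ m has mass c > 0. The measures w_n(ν ∧ m) are dominated by both w_n ν and m. It follows that m({ζ}) ≥ c almost surely. So ν is carried by a finite invariant set, and is invariant by Lemma 2.2(a). Then ν = δ_ζ with ζ fixed, a contradiction.

Finally, by Lemma 2.2(a), an atom of ν would lie in a finite orbit. Then ν would not be singular to the uniform measure on that orbit. So ν is non-atomic. ∎

### 5.2. Proof of Theorem C

Apply Lemma 3.1 to the characters A ↦ √2 tr(kA), for nonzero k ∈ M_2(ℤ). It shows that √2·P(n) equidistributes in M_2(ℝ)/M_2(ℤ). So there are b ∈ SL_2(ℤ) for which all entries of √2·b are arbitrarily close to integers.

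The same then holds for √2·b^{-1}, whose entries agree with those of √2·b up to sign and position. For finite D ⊂ SL_2(ℤ), the set Dx is a finite subset of √2ℤ² mod ℤ². Thus (9) holds with y = 0, and Proposition 5.1(i) applies. ∎

### 5.3. Proof of Theorem B

Let m be the Haar probability measure on X = G/Λ. The action of G is mixing by the Howe–Moore theorem, and is therefore mixing of all orders by Mozes [M]. This means that for measurable sets A_1, …, A_k,

$$m\Big(\bigcap_i g_i^{-1}A_i\Big)\to\prod_i m(A_i)\quad\text{when } g_ig_j^{-1}\to\infty\text{ for all }i\ne j. \tag{12}$$

We need a metric version of the super-switching elements of [FHTV].

**Lemma 5.2.** *For every finite Q ⊂ Γ there is b ∈ Γ such that, as n → +∞:*

- *b^n → ∞, and b^n y b^n → ∞ for all y ∈ Q;*
- *b^n y b^{−n} → ∞ and b^{−n} y b^n → ∞ for all non-central y ∈ Q.*

*Proof.* Let G act on its Lie algebra 𝔤 by Ad. A Zariski dense subgroup contains loxodromic elements [BQ3, Chapter 6]. So some b_0 ∈ Γ has an eigenvalue of modulus greater than one.

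Let 𝔭 and 𝔭′ be the sums of the generalized eigenspaces of b_0 for eigenvalues of modulus ≤ 1 and ≥ 1 respectively. They are subalgebras, and 𝔭 + 𝔭′ = 𝔤. They have equal dimension because b_0 preserves the Killing form. Hence both are proper and nonzero.

Consider the following Zariski open conditions on γ ∈ G:

1. yγ𝔭 ≠ γ𝔭, for a given non-central y ∈ Q;
2. yγ𝔭′ ≠ γ𝔭′, for a given non-central y ∈ Q;
3. yγ𝔭′ ≠ γ𝔭, for a given y ∈ Q.

Each condition holds for some γ. Indeed, the elements fixing every γ𝔭 form a proper closed normal subgroup, so they are central. The same applies to 𝔭′. If condition 3 failed for every γ, the stabilizer of 𝔭′ would also stabilize 𝔭. Then exp 𝔭 and exp 𝔭′ would both stabilize 𝔭, making 𝔭 an ideal.

By Zariski density and connectedness, some γ ∈ Γ satisfies all these conditions. Put b = γb_0γ^{-1}. Then b^n → ∞.

The norm ‖b^n v‖ grows at most polynomially for v ∈ γ𝔭, and exponentially for v ∉ γ𝔭. The same holds for b^{−n} and γ𝔭′.

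For non-central y ∈ Q, choose v ∈ γ𝔭 with yv ∉ γ𝔭. Then

$$\|\mathrm{Ad}(b^nyb^{-n})\|\ge\|b^nyv\|/\|b^nv\|\to\infty .$$

The argument for b^{−n} y b^n is symmetric. For any y ∈ Q, choose v ∈ γ𝔭′ with yv ∉ γ𝔭. Then

$$\|\mathrm{Ad}(b^nyb^{n})\|\ge\|b^nyv\|/\|b^{-n}v\|\to\infty. \qquad ∎$$

Now fix a finite set D ⊂ Γ and a nonempty open set U ⊂ X. The centre acts trivially on X, so we may assume that the elements of D are distinct modulo the centre. Let A be the closed set of x ∈ X for which no b ∈ Γ satisfies (9).

Take b from Lemma 5.2 with Q = DD^{-1}. The elements 1, b^n z and b^{−n} z, for z ∈ D, satisfy the divergence condition in (12). Therefore

$$0=m\Big(A\cap\bigcap_{z\in D}\big((b^nz)^{-1}U\cap(b^{-n}z)^{-1}U\big)\Big)\longrightarrow m(A)\,m(U)^{2|D|}.$$

So m(A) = 0.

Let D range over all finite subsets of Γ, and U over a countable base. Almost every x then satisfies (9) for all D and all nonempty open U. Such an x has a dense orbit, so it is not fixed. Proposition 5.1(ii) proves Theorem B. ∎

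By [EL], the measures in Theorem B have infinite first moment. I do not determine the optimal moment condition on G/Λ.

## References

[BdS] T. Bénard, N. de Saxcé, *Random walks with bounded first moment on finite-volume spaces*, arXiv:2111.14187.

[BFLM] J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, *Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus*, J. Amer. Math. Soc. 24 (2011), 231–280.

[BQ1] Y. Benoist, J.-F. Quint, *Mesures stationnaires et fermés invariants des espaces homogènes*, Ann. of Math. 174 (2011), 1111–1162.

[BQ2] Y. Benoist, J.-F. Quint, *Stationary measures and invariant subsets of homogeneous spaces (II)*, J. Amer. Math. Soc. 26 (2013), 659–734.

[BQ3] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.

[BS] E. Breuillard, C. Sert, *The joint spectrum*, arXiv:1809.02404.

[CGS] A. Cascioli, M. Gilabert Vio, E. Silva, *Stationary boundaries on the space of amenable subgroups and C∗-simplicity*, arXiv preprint, March 2026.

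[EK] A. Erschler, V. Kaimanovich, *Arboreal structures on groups and the associated boundaries*, Geom. Funct. Anal. 33 (2023).

[EL] A. Eskin, E. Lindenstrauss, *Random walks on locally homogeneous spaces*, preprint.

[F] H. Furstenberg, *Stiffness of group actions*, in Lie Groups and Ergodic Theory (Mumbai, 1996), Tata Inst. Fund. Res., 1998.

[FHTV] J. Frisch, Y. Hartman, O. Tamuz, P. Vahidi Ferdowsi, *Choquet–Deny groups and the infinite conjugacy class property*, Ann. of Math. 190 (2019).

[HS] W. He, N. de Saxcé, *Semisimple random walks on the torus*, arXiv:2204.11453.

[M] S. Mozes, *Mixing of all orders of Lie groups actions*, Invent. Math. 107 (1992); erratum, 119 (1995).

[PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[PSS] R. Prohaska, C. Sert, R. Shi, *Expanding measures: random walks and rigidity on homogeneous spaces*, arXiv:2104.09546.

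[T] J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972).
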